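\documentclass[a4paper,11pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage[shortlabels]{enumitem}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\softO}{\widetilde{O}}
\newcommand{\lo}{\operatorname{lo}}
\newcommand{\hi}{\operatorname{hi}}

\title{Subquadratic Distributed Gossip in Temporal Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An \emph{always-connected temporal graph} is a sequence of connected graphs on the same $n$ nodes, one for each round of communication. In the \emph{$k$-gossip} problem, $k\le n$ tokens start at arbitrary nodes and must all reach every node. A \emph{token-forwarding} algorithm may store, copy and send tokens, but may not combine them. Flooding the tokens one at a time takes $O(nk)$ rounds. Augustine et al.\ [DISC'16] asked whether, for $k=n$, any distributed token-forwarding protocol is significantly faster than this when the graphs are chosen by an oblivious adversary.

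We answer this question affirmatively. We give a randomized distributed protocol that solves $k$-gossip in $\softO(n\sqrt{k})$ rounds, from every initial placement of the tokens and with no assumption on degrees, expansion or stability. In each round, a node broadcasts $O(\log n)$ bits to its current neighbors, and then broadcasts one token with an $O(\log n)$-bit header. The protocol routes tokens through a hierarchy of hitting sets, an idea that we take from the temporal spanners of Bil\`o et al.\ [ESA'22].

We also consider \emph{centralized} online algorithms, which see the current graph but not the future ones. Here we improve the known bound of $\softO(n^{3/2})$ rounds to $\softO(n)$, which is optimal up to polylogarithmic factors.
\end{abstract}

\section{Introduction}

A \emph{temporal graph}, or dynamic network, is a graph whose edges change over time. In the model of Kuhn, Lynch, and Oshman~\cite{KLO10}, an adversary chooses a graph $G_t$ on a fixed set of $n$ nodes for each round $t$, subject only to $G_t$ being connected. A basic task in this model is \emph{$k$-gossip}: there are $k$ tokens, each initially known to some nodes, and every node has to learn all of them. When $k=n$ and each node starts with its own input, solving this task lets the nodes compute any function of the inputs. We study \emph{token-forwarding} algorithms, which treat tokens as indivisible objects.

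A single token can be flooded in $n-1$ rounds, so $O(nk)$ rounds suffice for $k$ tokens~\cite{KLO10}. In a static graph the floods can be pipelined, and $O(n+k)$ rounds are enough. In a temporal graph pipelining breaks down, because the edge taken by one token may be gone when the next token arrives. Indeed, Dutta, Pandurangan, Rajaraman, Sun, and Viola~\cite{DPRSV13} proved that token forwarding needs $\Omega(nk/\log n)$ rounds if the adversary chooses $G_t$ after seeing which token each node is about to broadcast.

This lower bound does not apply to an \emph{oblivious} adversary, which knows the algorithm but fixes all the graphs without seeing its random choices. Augustine, Avin, Liaee, Pandurangan, and Rajaraman~\cite{AALPR16} studied this setting for $k=n$. They considered the natural protocol \textsc{RandDiff}, in which neighbors compare their sets of tokens and send a random token from the difference, and showed that it can take $\widetilde{\Omega}(n^{3/2})$ rounds.\footnote{The symbols $\softO$ and $\widetilde{\Omega}$ hide factors polylogarithmic in $n$.} They obtained subquadratic upper bounds for a centralized algorithm, and for \textsc{RandDiff} on a restricted class of temporal graphs. The main question of their work was left open: \emph{is there a distributed token-forwarding protocol that solves $n$-gossip in significantly fewer than $n^2$ rounds against every oblivious adversary?}

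We are not aware of any earlier protocol that takes $O(n^{2-\delta})$ rounds for a constant $\delta>0$. This paper gives one.

\subsection{Our results}

\subparagraph*{A single source.}
We begin with the case in which one node knows all the tokens (Section~\ref{sec:single}), and we solve it in $O(n\sqrt{k}\log n)$ rounds.

Our starting point is the technique that Bil\`o, D'Angelo, Gual\`a, Leucci, and Rossi~\cite{BDGLR22} use to sparsify temporal graphs. They avoid paying for a long path by cutting it at a vertex of a hitting set, and they spend more on the few vertices of that set. We apply this principle to a flow of tokens. Local balancing of buffers sustains a constant rate of flow across distance $L$ in a changing graph, but it may first waste $\Theta(nL)$ rounds on filling the buffers. This is quadratic if $L=n$. We therefore choose $\softO(n/L)$ \emph{relays} that hit all balls of radius $L$, and each relay restarts the flow once it has learned all the tokens. Serving the relays takes $\softO(nL+nk/L)$ rounds, and we choose $L$ close to $\sqrt{k}$.

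\subparagraph*{Arbitrary initial placements.}
Our main result (Theorem~\ref{thm:main}) is a distributed protocol that solves $k$-gossip from any initial placement in $O(n\sqrt{k}\log^6 n)$ rounds, with high probability. For $k=n$ this is $\softO(n^{3/2})$, which answers the question above.

The difficulty is to gather the tokens at a few nodes. Here we use a whole hierarchy of hitting sets, as in~\cite{BDGLR22}. At each level, the number $p$ of nodes in charge of the tokens is halved and the radius $L$ is doubled. The product $pL$ is the same at all levels, and so is the cost of a level.

Like \textsc{RandDiff}, our protocol lets neighbors exchange information within a round before tokens are sent. It needs only one broadcast of $O(\log n)$ bits for this purpose. Moreover, each node sends the same token to all its neighbors.

\subparagraph*{Centralized online algorithms.}
Suppose that a scheduler sees the current graph and may send a different token on each edge. For this setting, \cite{AALPR16} gives an algorithm for $n$-gossip that takes $\softO(n^{3/2})$ rounds. In Section~\ref{sec:central} we solve $k$-gossip in $O(n\log^3 n+k\log^4 n)$ rounds. This is optimal up to polylogarithmic factors, since a static path already requires $\Omega(n)$ rounds. As far as we know, a near-linear bound was previously available only for a scheduler that knows all future graphs~\cite{DPRSV13}.

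\subsection{Related work}

Dutta et al.~\cite{DPRSV13} give two \emph{offline} algorithms, which know the entire temporal graph. One takes $O((n+k)\log^2 n)$ rounds and sends different tokens to different neighbors. The other takes $O(n\sqrt{k\log n})$ rounds and broadcasts one token per node and round. Our distributed protocol matches the latter bound up to polylogarithmic factors. They also give a distributed protocol that takes $\softO(n+k)$ rounds if each node initially knows each token independently with constant probability. Further lower bounds for adaptive adversaries appear in~\cite{HK12}.

Network coding, which sends linear combinations of tokens, solves gossip in $O(n+k)$ rounds if messages can carry $k$-bit headers~\cite{Haeupler11}. When tokens and messages have $\Theta(\log n)$ bits, the bound of Haeupler and Karger~\cite{HK11} for $k=n$ is $O(n^2/\log n)$. Always-connected temporal graphs are also studied in connection with exploration by a single agent; see~\cite{BGMRS25} and the references therein.

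Several of our tools come from earlier work. Moving packets from fuller to emptier buffers, analyzed by a quadratic potential, underlies the Slide protocol~\cite{Slide97} and the routing algorithm of Awerbuch and Leighton~\cite{AL94}. Pairing nodes with neighbors of extreme load is used for dynamic load balancing in~\cite{DFGN17}. Finishing with short floods from a random set of informed nodes, and repeatedly doubling such a set, are ideas from the offline algorithms of~\cite{DPRSV13}. Shifting tokens along paths of the current graph is used in the centralized algorithm of~\cite{AALPR16}. We control the number of copies of each token by a resampling step similar to that of particle filters~\cite{GSS93}. Our contributions are the use of relays to keep buffers small, and the hierarchy that gathers tokens without knowledge of the topology.

\section{Model and preliminaries}
\label{sec:model}

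Let $V$ be a set of $n$ nodes with distinct $O(\log n)$-bit identifiers. The adversary fixes connected undirected graphs $G_1,G_2,\dots$ on $V$, together with a placement of at most $k\le n$ tokens. Tokens have distinct $O(\log n)$-bit names. Each token starts at one or more nodes, and a node may start with many tokens. All nodes know $n$ and $k$, and start in round $1$.

In the \emph{distributed model}, nodes have private random bits, and round $t$ consists of two steps. In the first step, each node broadcasts $O(\log n)$ bits to its neighbors in $G_t$. In the second step, it broadcasts to the same neighbors another $O(\log n)$ bits and at most one token that it held at the start of the round.

In the \emph{centralized model}, a scheduler sees $G_t$ and the state of all nodes. For each edge of $G_t$ and each of its two directions, it chooses at most one token, which the sender must hold at the start of the round.

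Logarithms are in base $2$. Throughout the paper, $q$ is the least power of two with $q\ge\sqrt{k}$, and $\Lambda$ is the least power of two with $\Lambda\ge c\log n$, where $c\ge4$ is a large constant. We set $\varepsilon=1/\Lambda$. We assume that $n$ is sufficiently large. In particular, $q\Lambda^3\le n$, and all our algorithms end within the first $n^2$ rounds.

An event is \emph{negligible} if its probability is $e^{-\Omega(\Lambda)}$. A statement holds \emph{with high probability} (w.h.p.) if it holds outside a union of $n^{O(1)}$ negligible events. The hidden constants in these two definitions do not depend on $c$, so the choice of $c$ makes the failure probability smaller than any prescribed inverse polynomial. We use the following Chernoff bounds. If $X$ is a sum of independent random variables in $[0,1]$, $\mu^-\le\mathbb{E}[X]\le\mu^+$, and $0<\delta\le1$, then
\[
\Pr[X\ge(1+\delta)\mu^+]\le e^{-\delta^2\mu^+/3}
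\qquad\text{and}\qquad
\Pr[X\le(1-\delta)\mu^-]\le e^{-\delta^2\mu^-/2}.
\]
Every distributed subroutine uses fresh random bits and is padded to a fixed number of rounds, so all nodes know when it starts and ends.

To \emph{flood} a message means that, in each round, all nodes that know it broadcast it. By connectivity, each round informs a new node until all nodes are informed. Hence a flood of $T$ rounds informs at least $\min\{n,T+1\}$ nodes. In the same way, the nodes can find the minimum of a collection of $O(\log n)$-bit values in $n$ rounds, by always broadcasting the least value seen so far. We call this an \emph{election}.

We need two standard facts, which we prove in the form used later. The first provides our hitting sets.

\begin{lemma}
\label{lem:relays}
Let $L$ be an integer with $\Lambda\le L\le n$. Let $R$ contain each node independently with probability $\Lambda/L$, and let $r=n\Lambda/L$. W.h.p., the following hold within the first $n^2$ rounds:
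\begin{enumerate}[(a)]
\item $r/2\le|R|\le2r$;
\item in every $G_t$, every node is at distance at most $L$ from $R$;
\item a flood started simultaneously by all nodes of $R$, in any round, informs every node within $L$ rounds.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from the Chernoff bounds, since $r\ge\Lambda$. A fixed set of at least $L$ nodes misses $R$ with probability at most $e^{-\Lambda}$. Every ball of radius $L$ in $G_t$ has at least $L$ nodes, which gives (b).

For (c), fix a node $v$ and a round $t$. Let $B_i$ be the set of nodes from which a flood in rounds $t-i+1,\dots,t$ reaches $v$. Then $B_0=\{v\}$, and $B_{i+1}$ consists of $B_i$ and its neighbors in $G_{t-i}$. By connectivity $|B_L|\ge L$. The set $B_L$ does not depend on $R$, so it misses $R$ with negligible probability.
\end{proof}

The second fact is approximate counting, by the order-statistic estimator of~\cite{BJKST02}.

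\begin{lemma}
\label{lem:count}
Suppose that the nodes hold $N$ items in total, where $1\le N\le n^3$. In $n\Lambda^3$ rounds they can agree on a number $\widehat N$ such that $1-\varepsilon\le N/\widehat N\le1+\varepsilon$ w.h.p.
\end{lemma}
\begin{proof}
Let $\sigma=\Lambda^3$ and $U=n^3$. Each item draws an independent uniform key from $\{1,\dots,U\}$. The nodes find the $\sigma$ items with the smallest keys by $\sigma$ elections, breaking ties by node identifier and local index. If there are fewer than $\sigma$ items, this reveals $N$. Otherwise let $z$ be the last key found, and set $\widehat N=\sigma U/z$.

If $N/\widehat N<1-\varepsilon$, then at least $\sigma$ keys are at most $(1-\varepsilon)\sigma U/N$. The expected number of such keys is at most $(1-\varepsilon)\sigma$. If $N/\widehat N>1+\varepsilon$, then the threshold $(1+\varepsilon)\sigma U/N$ is less than $U$, and fewer than $\sigma$ keys are at most this threshold. The expected number of such keys is at least $(1+\varepsilon)\sigma-1\ge(1+\varepsilon/2)\sigma$. Since $\varepsilon^2\sigma=\Lambda$, both events are negligible.
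\end{proof}

\section{Gossip from a single source}
\label{sec:single}

In this section we describe the subroutine that moves tokens in our distributed protocols, which we call a \emph{wave}. As a first application, we solve the single-source case in $O(n\sqrt{k}\log n)$ rounds.

\subsection{Our wave subroutine}

A wave is started by a node $s$, its \emph{owner}, that holds a list of $a\ge1$ tokens. The list may contain repetitions. The wave uses a set $R$ of \emph{relays}, a radius $L$, and an integer quota $K\ge1$. All nodes know $a$, $L$, and $K$, and each node knows whether it is a relay. We set $H=4L+2$.

Tokens travel in \emph{packets}. A packet has a \emph{label} in $\{1,\dots,a\}$ and contains the corresponding entry of the list. At the start of a round, each node $v$ has one of three roles, which determines its \emph{height} $h(v)$.
\begin{description}
\item[Sources] are the owner and the relays that have absorbed $K$ packets. They have height $H$.
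\item[Sinks] are the other relays. They have height $0$. A sink \emph{absorbs} each packet transferred to it: it records the label and the token, and the packet moves no further.
\item[Carriers] are the nodes outside $R\cup\{s\}$. A carrier has a buffer of packets, initially empty. Its height is the number of packets in the buffer.
\end{description}
In each round, every source creates a packet with an independent uniform label. If the source does not know the corresponding entry, the packet is \emph{blank}, but it moves like any other packet. We will see that w.h.p.\ this never happens.

We order the nodes by height, breaking ties by identifier. Let $\lo(v)$ and $\hi(v)$ be the least and the greatest neighbor of $v$ in the current graph. An ordered pair $(x,y)$ is a \emph{transfer} if
\[
y=\lo(x),\qquad x=\hi(y),\qquad\text{and}\qquad h(x)>h(y).
\]
For each transfer $(x,y)$, one packet moves from $x$ to $y$. Algorithm~\ref{alg:wave} implements this rule in the distributed model.

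\begin{algorithm}[t]\small
\caption{\small One round of a wave at node $v$.}
\label{alg:wave}
\textbf{Step 1:} broadcast the identifier of $v$ and $h(v)$\;
Compute $\lo(v)$ and $\hi(v)$ from the messages received\;
\lIf{$v$ is a source}{offer a new packet with a uniform label}
\lIf{$v$ is a carrier and $h(v)>0$}{offer the most recently stored packet in the buffer}
\textbf{Step 2:} broadcast the identifiers of $v$, $\lo(v)$, and $\hi(v)$, and the offered packet, if any\;
\lIf{$v$ is a source or $(v,\lo(v))$ is a transfer}{discard the offered packet}
\lIf{$(\hi(v),v)$ is a transfer}{store or absorb the packet offered by $\hi(v)$}
Ignore all other packets, and update the role and the height of $v$\;
\end{algorithm}

After the second step, both endpoints of an edge know whether they form a transfer. Thus a packet that has left its source is never lost or duplicated. Each node is the sender of at most one transfer per round, and the receiver of at most one. A receiver has height less than $H$, so heights never exceed $H$ and sources never receive packets.

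\begin{lemma}
\label{lem:wave}
Suppose that $R$ has property (b) of Lemma~\ref{lem:relays}. After $T$ rounds of a wave, the total number of absorbed packets is at least
\[
\min\bigl\{\,T/2-nH,\ K\,|R\setminus\{s\}|\,\bigr\}.
\]
\end{lemma}
\begin{proof}
If no sink is left after $T$ rounds, then exactly $K|R\setminus\{s\}|$ packets have been absorbed. We may therefore assume that there is a sink in every round. We first show that, in each round,
\begin{equation}
\label{eq:drop}
\sum_{\text{transfers }(x,y)}\bigl(h(x)-h(y)-1\bigr)\ \ge\ H/2.
\end{equation}

Consider the set of nodes within distance $L$ of a source, and the set of nodes within distance $L$ of a sink. Both are non-empty, and by property (b) they cover $V$. Since the current graph is connected, they intersect or are joined by an edge. Hence there is a path $\pi$ from a source to a sink with at most $2L+1=H/2$ edges.

Let $(u,v)$ be an edge of $\pi$ with $h(u)>h(v)$. Consider all adjacent pairs $(x,y)$ such that $x$ is at least $u$ and $y$ is at most $v$ in our order. Choose one with the greatest $x$ and, subject to this, the least $y$. Then $y=\lo(x)$ and $x=\hi(y)$, as otherwise the pair could be improved. Thus $(x,y)$ is a transfer, and its interval $[h(y),h(x)]$ contains $[h(v),h(u)]$.

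The path $\pi$ starts at height $H$ and ends at height $0$, so the intervals of its descending edges cover $[0,H]$. We have therefore found a set of at most $H/2$ transfers whose intervals cover $[0,H]$. They contribute at least $H-H/2$ to the sum in~\eqref{eq:drop}. All other terms are non-negative, and~\eqref{eq:drop} follows.

Now let $\Phi$ be the sum of $h(v)(h(v)+1)/2$ over all carriers $v$. In one round, the term of $v$ increases by $h(v)+1$ if $v$ only receives, decreases by $h(v)$ if $v$ only sends, and is unchanged if $v$ does both. Hence, in a round in which $j$ transfers leave sources, the change in $\Phi$ is at most
\[
jH+\sum_{\text{transfers }(x,y)}\bigl(h(y)+1-h(x)\bigr)\ \le\ jH-H/2.
\]
The potential starts at $0$ and is never negative. It follows that at least $T/2$ packets leave the sources in $T$ rounds. At most $nH$ of them are still in buffers, and the others have been absorbed.
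\end{proof}

\begin{lemma}
\label{lem:labels}
Fix the owner, its list, the parameters of the wave, and $R$. Then the number of packets absorbed by each relay is determined, and the labels of all absorbed packets are independent and uniform. If $K\ge a\Lambda$ and $a\le n^2$, then w.h.p.\ every source knows the whole list and no packet is blank.
\end{lemma}
\begin{proof}
Roles, heights, and transfers do not depend on labels, and neither does the choice of which stored packet to offer. Hence the source and the round of creation of every absorbed packet are determined. Distinct absorbed packets were created separately, which proves the first claim.

The $K$ packets absorbed by a relay that becomes a source miss a given label with probability $(1-1/a)^K\le e^{-\Lambda}$. Thus w.h.p.\ every such relay has absorbed every label. In that case there is no first blank packet: its creator would have absorbed only non-blank packets, and so would know the whole list.
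\end{proof}

\subsection{Our single-source protocol}

Suppose that a node $s$ has $a\le k$ tokens to deliver. The protocol has three phases.
\begin{description}
\item[Initialization:] Node $s$ floods the number $a$. The nodes sample $R$ as in Lemma~\ref{lem:relays} with $L=q\Lambda$, so that $r=n/q$.
\item[Wave:] Node $s$ runs a wave with quota $K=k\Lambda$ for $T=\lceil 2(nH+2rK)\rceil$ rounds.
\item[Delivery:] For $i=1,\dots,a$, the relays flood the $i$-th token for $L$ rounds. A node that starts or receives this flood marks the token as \emph{delivered}.
\end{description}

\begin{theorem}
\label{thm:single}
The above protocol takes $O(n\sqrt{k}\log n)$ rounds. W.h.p., at its end every node holds all the tokens of $s$ and has marked them as delivered.
\end{theorem}
\begin{proof}
Assume that $R$ has the three properties of Lemma~\ref{lem:relays}. Then $T/2-nH\ge K|R|$. No relay absorbs more than $K$ packets, so Lemma~\ref{lem:wave} shows that all relays are sources at the end of the wave. By Lemma~\ref{lem:labels}, w.h.p.\ they all know the whole list. By property (c), each flood of the last phase reaches every node.

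The number of rounds is $O(n+nL+rK+kL)=O(nq\Lambda)$, since $k\le q^2$ and $k\le n$.
\end{proof}

\section{Gossip from arbitrary initial placements}
\label{sec:general}

We now remove the assumption that the tokens start at one node. Running Theorem~\ref{thm:single} for each of $p$ nodes with $k/p$ tokens would cost about $n\sqrt{kp}$ rounds. We stop each wave much earlier, as soon as it has produced enough packets for a random set of at most $p/2$ relays to take over. We first describe this halving step, and then use it to build the hierarchy.

\subsection{Our halving step}

A \emph{pile} is a multiset of tokens held by a node, which we again call its owner. The \emph{multiplicity} of a token is its total number of copies in all piles. Let $p$ be a power of two with $2\Lambda\le p\le2q\Lambda$. The halving step assumes that
\begin{equation}
\label{eq:invariant}
\text{there are at most $p$ piles, and every non-zero multiplicity lies in $[\Lambda^3,16\Lambda^4]$.}
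\end{equation}
In particular, the piles have total size at most $M=16q^2\Lambda^4$. The step uses the parameters
\[
L=\frac{q\Lambda^4}{p},\qquad
r=\frac{n\Lambda}{L},\qquad
K=\frac{M\Lambda}{p},\qquad
B=\frac{8nL}{\Lambda},\qquad
\theta=\frac{q\Lambda^3}{8n},
\]
and, as before, $H=4L+2$. The numbers $L$, $K$, $B$, and $M/p$ are integers, and we have $\Lambda\le L\le n$ and $\theta\le1$. Direct substitution gives
\begin{equation}
\label{eq:params}
\theta r=\frac p8,\qquad
\frac{\theta B}{K}=\frac{\Lambda}{16},\qquad
B=\frac{8nq\Lambda^3}{p}\le4nq\Lambda^2=\frac{Kr}{4}.
\end{equation}
The step has three phases.
\begin{description}
\item[Initialization:] The nodes sample $R$ as in Lemma~\ref{lem:relays}. Each relay independently becomes a \emph{hub} with probability $\theta$. Each owner splits its pile into as few \emph{parcels} of size at most $M/p$ as possible. There are at most $2p$ parcels in total. The nodes hold $2p$ elections to put the parcels in a common order and to announce their sizes.
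\item[Waves:] For each parcel $P$ in turn, its owner runs a wave with list $P$, relay set $R$, and quota $K$, for $2(nH+B)$ rounds. Buffers and counters are reset between waves. Hubs behave like all other relays.
\item[Resampling:] Let $N_P$ be the number of packets absorbed by hubs during the wave of $P$. For each $P$, the nodes compute an estimate $\widehat N_P$ by Lemma~\ref{lem:count}. Each of these $N_P$ packets is then \emph{kept} independently with probability $\min\{1,|P|/\widehat N_P\}$. The old piles are dropped, and the new pile of a hub consists of the tokens in its kept packets.
\end{description}

A token may be absorbed by many hubs. The purpose of resampling is to prevent the total size of the piles from growing too much from one level to the next.

\begin{lemma}
\label{lem:halve}
The halving step takes $O(nq\Lambda^4)$ rounds. If~\eqref{eq:invariant} holds, then w.h.p.\ the step leaves at most $p/2$ piles, and a token of multiplicity $m$ has new multiplicity between $(1-\varepsilon)^2m$ and $(1+\varepsilon)^2m$.
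\end{lemma}
\begin{proof}
The waves take $O(p(nH+B))=O(npL)=O(nq\Lambda^4)$ rounds. The elections and the estimates take $O(pn\Lambda^3)=O(nq\Lambda^4)$ rounds.

Fix a set $R$ with the properties of Lemma~\ref{lem:relays}. By~\eqref{eq:params}, the expected number of hubs is at most $2\theta r=p/4$. Since $p\ge2\Lambda$, w.h.p.\ there are at most $p/2$ hubs, and hence at most $p/2$ new piles.

Next we show that the hubs absorb enough packets of each parcel $P$. Let $b_x\le K$ be the number of packets that relay $x$ absorbs in the wave of $P$. By Lemma~\ref{lem:labels}, these numbers are now fixed; in particular, they do not depend on which relays are hubs. We have $|R|-1\ge r/2-1\ge r/4$, so Lemma~\ref{lem:wave} and~\eqref{eq:params} give
\[
\sum_{x\in R}b_x\ \ge\ \min\{B,Kr/4\}=B.
\]
Thus $N_P/K=\sum_{\text{hubs }x}b_x/K$ is a sum of independent variables in $[0,1]$, with mean at least $\theta B/K=\Lambda/16$. W.h.p.\ we therefore have $N_P\ge K$. Also $N_P\le nK\le n^3$, so Lemma~\ref{lem:count} applies and w.h.p.\ $N_P/\widehat N_P\in[1-\varepsilon,1+\varepsilon]$. Since $K\ge\Lambda|P|$, it follows that $|P|/\widehat N_P\le1$.

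Fix hubs and estimates with these properties for all parcels. Nothing fixed so far depends on labels, so the labels of the absorbed packets are still independent and uniform. Consider a token with $m_P$ copies in parcel $P$, and let $m=\sum_Pm_P$. If $m=0$ there is nothing to prove. Otherwise, let $X$ be the number of kept packets whose label points to a copy of this token. Then $X$ is a sum of independent indicator variables, and
\[
\mathbb{E}[X]=\sum_PN_P\cdot\frac{m_P}{|P|}\cdot\frac{|P|}{\widehat N_P}
=\sum_Pm_P\,\frac{N_P}{\widehat N_P}
\ \in\ [(1-\varepsilon)m,\,(1+\varepsilon)m].
\]
Since $\varepsilon^2m\ge\Lambda$, the Chernoff bounds show that $(1-\varepsilon)^2m\le X\le(1+\varepsilon)^2m$ w.h.p. Finally, Lemma~\ref{lem:labels} shows that w.h.p.\ no packet is blank, in which case $X$ is the new multiplicity of the token. A union bound completes the proof.
\end{proof}

\subsection{Our general protocol}

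The halving step can handle up to $2q\Lambda$ piles. To enter the hierarchy, we first copy every token to enough nodes for a random set of this size to hit them.

\begin{lemma}
\label{lem:spread}
In $O(nq\Lambda)$ rounds the nodes can ensure that, w.h.p., every token is held by at least $n/q$ nodes.
\end{lemma}
\begin{proof}
Elect a leader and repeat the following $\Lambda$ times. The leader draws a function from a universal family that maps token names to $\{1,\dots,2k\}$, and floods its $O(\log n)$-bit description~\cite{CW79}. Then there are $2k$ slots of $\lceil n/q\rceil$ rounds each. In every round of slot $i$, each node that holds tokens with hash value $i$ broadcasts one of them.

In each repetition, a given token collides with no other token with probability at least $1/2$. In that case it is flooded throughout its slot, and it reaches at least $n/q$ nodes. The probability that this fails in all repetitions is at most $2^{-\Lambda}$. Each repetition takes $O(n+k\lceil n/q\rceil)=O(nq)$ rounds.
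\end{proof}

Let $S(v)$ be the set of tokens that node $v$ holds after this phase. We do not update these sets later. Some tokens may have far more than $n/q$ holders, and sampling $q\Lambda$ owners at once would give them too large a multiplicity. We therefore work in \emph{stages} with increasing sampling probabilities. Tokens with many holders are delivered in early stages, and are left out of the later ones. Algorithm~\ref{alg:main} gives the complete protocol.

\begin{algorithm}[t]\small
\caption{\small Distributed $k$-gossip from an arbitrary initial placement.}
\label{alg:main}
Run the procedure of Lemma~\ref{lem:spread}; each node $v$ records $S(v)$\;
\For{$i=0,1,\dots,\log(q\Lambda)$}{
  Each node is selected independently with probability $2^i/n$\;
  Each selected node $v$ forms a pile with $2\Lambda^3$ copies of every token of $S(v)$ that it has not marked as delivered\;
  \lFor{$p=2q\Lambda,\ q\Lambda,\ \dots,\ 2\Lambda$}{run the halving step with parameter $p$}
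  \For{$j=1,\dots,\Lambda$}{
    Elect a node with a non-empty pile, if there is one\;
    This node delivers the distinct tokens of its pile by Theorem~\ref{thm:single}, and drops the pile\;
  }
}
\end{algorithm}

\begin{lemma}
\label{lem:stage}
Suppose that a stage starts with at most $2q\Lambda$ piles, and that every token occurs in at most $4\Lambda$ of them. Then w.h.p., at the end of the stage, every node holds all the tokens of these piles and has marked them as delivered.
\end{lemma}
\begin{proof}
Initially, every non-zero multiplicity lies in $[2\Lambda^3,8\Lambda^4]$. The stage runs $\log(2q)\le\log n\le\Lambda/4$ halving steps. We have
\[
(1-\varepsilon)^{\Lambda/2}\ge\tfrac12
\qquad\text{and}\qquad
(1+\varepsilon)^{\Lambda/2}\le e^{1/2}<2.
\]
By induction and Lemma~\ref{lem:halve}, w.h.p.\ each multiplicity stays within a factor $2$ of its initial value, and~\eqref{eq:invariant} holds before every halving step. After the last step there are at most $\Lambda$ piles, and together they contain every token of the initial piles. Each of them has at most $k$ distinct tokens, so the claim follows from Theorem~\ref{thm:single}.
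\end{proof}

\begin{theorem}
\label{thm:main}
For every $k\le n$, every initial placement of the tokens, and every always-connected temporal graph chosen by an oblivious adversary, Algorithm~\ref{alg:main} solves $k$-gossip in the distributed model in $O(n\sqrt{k}\log^6n)$ rounds, w.h.p.
\end{theorem}
\begin{proof}
Fix sets $S(v)$ that satisfy the conclusion of Lemma~\ref{lem:spread}. In each stage, the expected number of selected nodes is at most $q\Lambda$. Hence w.h.p.\ no stage selects more than $2q\Lambda$ nodes.

Consider a token $\tau$, and let $V_\tau=\{v:\tau\in S(v)\}$. Let $i_\tau$ be the least $i\ge0$ such that $2^i|V_\tau|/n\ge\Lambda$. Since $n/q\le|V_\tau|\le n$, we have $1\le i_\tau\le\log(q\Lambda)$. In every stage $i\le i_\tau$, the expected number of selected nodes of $V_\tau$ is less than $2\Lambda$, so w.h.p.\ at most $4\Lambda$ are selected. In stage $i_\tau$, at least one is selected, except with probability at most $e^{-\Lambda}$.

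Fix selections with these properties for all tokens. We show by induction on $i$ that, w.h.p., after stage $i$ all nodes hold and have marked every token $\tau$ with $i_\tau\le i$. In stage $i$, the tokens with $i_\tau<i$ occur in no pile, by the induction hypothesis. Every other token occurs in at most $4\Lambda$ piles, so Lemma~\ref{lem:stage} applies. A token with $i_\tau=i$ belongs to $S(v)$ for some selected node $v$. Either $v$ puts it in its pile, or $v$ has already marked it, which means that it was in a pile of an earlier stage. In both cases, Lemma~\ref{lem:stage} shows that all nodes hold and have marked it after stage $i$.

There are $O(\log n)$ stages. Each consists of $O(\log n)$ halving steps of $O(nq\Lambda^4)$ rounds, followed by $\Lambda$ elections and single-source executions of $O(nq\Lambda)$ rounds. The total is $O(nq\Lambda^6)=O(n\sqrt{k}\log^6n)$. Apart from tokens, each message contains a constant number of integers that are polynomially bounded in $n$, as the model requires.
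\end{proof}

The two steps of a round can be carried out in two ordinary broadcast rounds on the same graph. Taking the inputs of the nodes as tokens, we obtain the following.

\begin{corollary}
Suppose that each node broadcasts one message of $O(\log n)$ bits per round, that $n$ is known, and that an oblivious adversary chooses connected graphs with $G_{2t-1}=G_{2t}$ for all $t$. Then the nodes can compute any function of their $O(\log n)$-bit inputs in $O(n^{3/2}\log^6n)$ rounds, w.h.p.
\end{corollary}

\section{Centralized online gossip}
\label{sec:central}

In a wave, large buffers are needed only to indicate the direction of the flow. A scheduler that sees the current graph can choose the direction itself. We show that this leads to a near-linear bound.

We use the following operation. Every node has a buffer of exactly $b$ \emph{items}, each of which is a packet or a placeholder. Suppose that we are given at most $b$ simple paths of the current graph, no two of which use an edge in the same direction. In a \emph{shift}, the first node of each path sends a new packet. Each inner node forwards an item from its buffer, using distinct items for distinct paths, and stores the item that it receives. The last node of each path \emph{consumes} the item that it receives. Items are chosen from buffers without regard to the tokens they contain.

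A shift takes one round and preserves the size of every buffer. Hence, after any sequence of shifts, all but at most $nb$ of the created packets have been consumed.

\subsection{Gathering the tokens}

\begin{lemma}
\label{lem:gather}
In the centralized model, all tokens can be brought to any given node $z$ in $O(n\log n)$ rounds.
\end{lemma}
\begin{proof}
Suppose that $z$ lacks $k'\ge1$ tokens. Reset each buffer to one placeholder. For each missing token, perform $\lceil2n/k'\rceil$ shifts. Each of them uses one path of the current graph from an initial holder of the token to $z$, and creates a packet containing the token. This takes at most $2n+k'\le3n$ rounds in total.

If a token is still missing afterwards, then all its $\lceil2n/k'\rceil$ packets are in buffers. The buffers hold $n$ items in total, so at most $k'/2$ tokens are still missing. Repeating this $O(\log n)$ times proves the lemma.
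\end{proof}

\subsection{Distributing the tokens}

The scheduler orders the nodes uniformly at random. For $i=0,\dots,\lceil\log n\rceil$, let $A_i$ consist of the first $\min\{n,2^i\}$ nodes.

\begin{lemma}
\label{lem:paths}
W.h.p., the following holds for every round $t\le n^2$, every $i<\lceil\log n\rceil$, and every $Y\subseteq A_{i+1}\setminus A_i$. The graph $G_t$ contains at least $|Y|/\Lambda$ simple paths that start in $A_i$, end at distinct nodes of $Y$, and use each edge at most once in each direction.
\end{lemma}
\begin{proof}
Independently of the random order, fix a spanning tree of $G_t$ and a closed walk that traverses each of its edges once in each direction. Mark one occurrence of every node on this walk. The marks define a cyclic order on $V$.

Given $A_{i+1}$, the set $A_i$ is a uniform subset of $A_{i+1}$ of a fixed size, which is at least $|A_{i+1}|/2$. Thus any $\Lambda$ given nodes of $A_{i+1}$ all lie outside $A_i$ with probability at most $2^{-\Lambda}$. It follows that w.h.p., for all $t$ and $i$, the set $A_i$ hits every sequence of $\Lambda$ distinct nodes of $A_{i+1}$ that are consecutive in the cyclic order induced on $A_{i+1}$.

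Cut the walk at the marks of $A_i$. Each piece starts in $A_i$ and contains fewer than $\Lambda$ marks of $A_{i+1}\setminus A_i$. Hence at least $|Y|/\Lambda$ pieces contain a mark of $Y$. In each of them, take the subwalk up to one such mark and remove its cycles.
\end{proof}

\begin{theorem}
\label{thm:central}
For every $k\le n$ and every initial placement of the tokens, $k$-gossip can be solved in the centralized model, against an oblivious adversary, in $O(n\log^3n+k\log^4n)$ rounds w.h.p.
\end{theorem}
\begin{proof}
Fix an order that satisfies Lemma~\ref{lem:paths}, and gather all tokens at the only node of $A_0$ by Lemma~\ref{lem:gather}. Suppose that all nodes of $A_i$ know all tokens. We show how to inform $A_{i+1}$.

Every packet created by a node of $A_i$ contains an independent uniform token. A node of $A_{i+1}\setminus A_i$ is \emph{unfinished} until it has consumed $K=k\Lambda$ packets, not counting placeholders. We proceed in epochs. If an epoch starts with $b\ge1$ unfinished nodes, we reset each buffer to $b$ placeholders. In each round we apply Lemma~\ref{lem:paths} to the set of unfinished nodes, and we shift along the resulting paths, of which there are at most $b$. The epoch ends when at most $b/2$ nodes are unfinished.

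Each round of the epoch creates at least $b/(2\Lambda)$ packets. At most $bK$ packets are consumed during the epoch, and at most $nb$ remain in buffers. Therefore the epoch lasts at most $2\Lambda(n+K)$ rounds. After $O(\log n)$ epochs no node is unfinished.

The movement of the packets does not depend on the tokens they contain. Each node of $A_{i+1}\setminus A_i$ has thus consumed $K$ independent uniform tokens, and it misses a given token with probability at most $e^{-\Lambda}$. Hence w.h.p.\ all nodes of $A_{i+1}$ know all tokens.

Summing over the $O(\log n)$ values of $i$, the number of rounds is $O(\Lambda(n+K)\log^2n)=O(n\log^3n+k\log^4n)$.
\end{proof}

\section{Conclusions}

We showed that distributed token forwarding solves $k$-gossip in $\softO(n\sqrt{k})$ rounds in every always-connected temporal graph chosen by an oblivious adversary. In particular, $n$-gossip takes $\softO(n^{3/2})$ rounds. For centralized online algorithms, we showed that $\softO(n)$ rounds suffice, which is tight up to polylogarithmic factors.

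We do not prove that the distributed bound is optimal, and the main remaining question is whether $\softO(n)$ rounds suffice there too. Two further questions concern the model. Our wave uses the first step of each round to avoid losing or duplicating packets, and we do not know whether a polynomial improvement over $nk$ is possible without that step. We also rely on the graphs being independent of the relays. Our results therefore do not cover an adversary that sees the states of the nodes before it chooses each graph.

\end{document}
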